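\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsfonts,amssymb}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\newcommand{\Hom}{{\rm Hom}}
\newcommand{\End}{{\rm End}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Inj}{{\rm Inj}}
\newcommand{\Herm}{{\rm Herm}}
\newcommand{\Skew}{{\rm Skew}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Sel}{{\rm Sel}}
\newcommand{\Br}{{\rm Br}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\Conf}{{\rm Conf}}
\newcommand{\coker}{{\rm coker}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\GG}{{\mathbb G}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cQ}{{\cal Q}}
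\newcommand{\cT}{{\cal T}}
\newcommand{\cV}{{\cal V}}
\newcommand{\cW}{{\cal W}}
\newcommand{\ra}{\rightarrow}
\newcommand{\eps}{\varepsilon}
\begin{document}

\begin{center}
{\LARGE\bf The Galois Structure of Brauer Groups and\\
\vspace*{0.4cm} Tate--Shafarevich Groups in Families}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{quote}
{\footnotesize {\bf Abstract}. For any finite group $G$, we determine
which $G$-modules occur, and how often, as Brauer groups of elliptic
surfaces and as Tate--Shafarevich groups of abelian varieties in
quadratic twist families over large finite fields. The answer applies at
odd primes, including divisors of $|G|$, and is a mass formula whose
weight is computed from a refined Euler characteristic.

}
\end{quote}

\section*{Introduction}

Let a finite group $G$ act freely on a smooth projective surface $X$
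defined over a finite field. When $\Br(X)$ is finite, Chinburg, Kolster,
Pappas and Snaith \cite{CKPS} attach to $R\Gamma(X,\GG_m)$ a class in
$K_0(\ZZ[G])$. Burns, K\"ock and Snaith \cite{BKS} refine it to a class
in the Grothendieck group $K_0T(\ZZ[G])$ of finite modules of finite
projective dimension, where it can be compared with values of
$L$-functions. At a prime dividing $|G|$, however, such a class is far
from determining a module. Two questions therefore remain: which
$G$-modules occur as $\Br(X)$, and how often? We answer them for
quadratic twist families of elliptic surfaces. The Brauer group is then a
Tate--Shafarevich group, and we work throughout with abelian varieties of
any dimension.

Let $k_0$ be a finite field of odd characteristic $p$. Let
$\tilde C\ra C$ be a tamely ramified Galois cover, with group $G$, of
smooth projective geometrically connected curves over $k_0$, and let
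$A\ne0$ be a polarized abelian variety over $k_0(C)$. We fix a finite set
$Z$ of closed points of $C$ which contains the branch points, the points
of bad reduction and a rational point $z_0$. We also fix a non-empty
finite set $\Sigma$ of primes $l$ with the following properties:\\
(i) $l$ divides neither $2p$ nor the degree of the polarization.\\
(ii) $A[l]$ is tamely ramified, and is absolutely irreducible over
$\bar k_0(\tilde C)$.\\
(iii) $l$ does not divide the order of any geometric component group of
the N\'eron model of $A$ over $\tilde C$.\\
(iv) At each point of $\tilde C$ whose ramification index over $C$ is
divisible by $l$, inertia fixes no non-zero element of $A[l]$.\\
The primes in $\Sigma$ are allowed to divide $|G|$, and (iv) is empty if
the cover is \'etale. We put $\Lambda:=\prod_{l\in\Sigma}\ZZ_l[G]$.

Let $k$ be an extension of $k_0$ with $q$ elements, and put $K:=k(C)$ and
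$L:=k(\tilde C)$. Let $\cQ_d(k)$ be the set of quadratic extensions $f$
of $K$ whose branch divisor has degree $2d$ and does not meet $Z$. Each
$f$ defines a twist $A_f$ of $A$. If $\Sha(A_f/L)$ is finite, the
Cassels--Tate pairing makes its $\Sigma$-primary part a {\em symplectic
module}, that is, a finite $\Lambda$-module with a perfect, alternating,
$G$-invariant pairing into $\QQ/\ZZ$.

A finite cohomologically trivial $\Lambda$-module $M$ is the cokernel of
an injective endomorphism $\xi$ of a free $\Lambda$-module. We define its
{\em weight} by
\[w(M):=\prod_{l\in\Sigma}\ \prod_\chi
|\det\chi(\xi)|_l^{-\nu(\chi)},\]
where $\chi$ runs through the irreducible $\bar\QQ_l$-representations of
$G$ and $\nu(\chi)\in\{1,0,-1\}$ is the Frobenius--Schur indicator. The
weight depends only on the class of $M$ in $K_0T(\Lambda)$.

The main result, Theorem~(4.2), implies the following. Consider those
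$f\in\cQ_d(k)$ for which $L(A_f,\chi,s)$ has root number $+1$ whenever
$\nu(\chi)=1$. For every cohomologically trivial symplectic module $M$,
the proportion of these $f$ for which $A_f(L)$ is finite and
$\Sha(A_f/L)_\Sigma\cong M$ tends to
\begin{equation}\label{mass}
c\cdot\frac{w(M)}{|\Aut(M)|},
\end{equation}
and these numbers add up to $1$. Here isomorphisms and automorphisms
respect both the $G$-action and the pairing. The limit is taken as $q$
and $d$ tend to infinity {\em independently}; thus the error is as small
as we please over one sufficiently large field $k$, for all large $d$.
The constant is $c=\prod_Vc_V$, where $V$ runs through the simple
$\Lambda$-modules up to duality and, with $Q:=|\End_G(V)|$,
\[c_V:=\begin{cases}
\prod_{i\ge1}(1+Q^{-i})^{-1}&\text{if $V$ is orthogonal or symplectic,}\\
\prod_{i\ge1}(1+Q^{1/2-i})^{-1}&\text{if $V$ is unitary,}\\
\prod_{i\ge1}(1-Q^{-i})&\text{if $V$ is not self-dual.}
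\end{cases}\]
For arbitrary root numbers, the theorem says that the Selmer group is
distributed like the kernel of a large random skew-hermitian matrix over
$\Lambda$, acting on a module tensored with $\QQ/\ZZ$. As a consequence,
for every finite group $G$, every cohomologically trivial symplectic
module of order prime to $2p$ is the corresponding primary part of the
finite Brauer group of a surface on which $G$ acts freely
(Corollary~(4.3)).

For the trivial group, (\ref{mass}) is the prediction of Delaunay
\cite{Del}, and the matrix model is due to Bhargava, Kane, Lenstra,
Poonen and Rains \cite{BKLPR}. Feng, Landesman and Rains \cite{FLR}
established their heuristics for the family of all elliptic curves over
$\FF_q(t)$, letting $q$ tend to infinity first. The closest earlier
result is that of Ellenberg and Landesman \cite{EL}, who treat quadratic
twists and let $d$ tend to infinity first; Landesman and Levy \cite{LL}
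then found the moments for fixed large $q$. These papers concern abelian
groups without Galois action. Both \cite{EL} and \cite{LL} also assume
that $A$ has a semistable fibre of toric rank one and that
$l>2\dim A+1$, in order to apply the monodromy methods of Katz \cite{Ka2}
and Hall \cite{Ha}. We need neither assumption. For non-trivial $G$,
refined Euler characteristics of abelian varieties over function fields
are computed in \cite{BKK}, and structural results on individual Selmer
modules over number fields are given in \cite{BMW}. For $2$-Selmer groups
in the presence of extra endomorphisms, see \cite{BFM}. If $|G|$ is prime
to $\Sigma$, formula (\ref{mass}) breaks up into the known laws for
general, alternating, symmetric and hermitian matrices (see \cite{BKLPR},
\cite{CKLPW}, \cite{Lee}). Otherwise it does not, and we have not found
it in the literature, even as a conjecture.

The proof runs as follows. The Selmer group is the module of fixed points
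of an isometry $F$ of a projective hermitian module $W$. In \S1 we
replace $1-F$ by a skew-hermitian form, and we show that two opposite
Heisenberg subgroups suffice to make a group of isometries highly
transitive. In \S2 we derive (\ref{mass}) for random skew-hermitian
forms. In \S3 we produce the Heisenberg subgroups inside the monodromy
group by dragging a pair of branch points around $C$. We also bound Betti
numbers uniformly in $d$, using the stability theorem of Ellenberg,
Venkatesh and Westerland \cite{EVW}. These results are combined in \S4.

Several tools are adapted from elsewhere. The count in Theorem~(2.4) is
modelled on \S3 of \cite{BKLPR}. Parity conditions are used to make a
moment problem determinate in \cite{SW} and \cite{EL}. Unipotent elements
over group rings are obtained from mapping classes in \cite{Lo}. The
passage to characteristic $0$ and bounds of the kind given in
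Proposition~(3.4) follow \cite{EVW} and \cite{EL}.

We prove nothing at the primes $2$ and $p$, and our error term tends to
zero only as $q$ grows. We obtain the finiteness of the Brauer group only
for most of the surfaces in question; the general finiteness conjecture
is not touched.

\bigskip

{\em Notations.} Projective and semisimple modules are finitely generated
left modules. We let $J$ be the Jacobson radical of $\Lambda$, and a bar
denotes reduction of modules and maps modulo $J$. A map $a$ is
{\em radical} if $\bar a=0$. The letters $m$ and $n$ denote integers
whose set of prime divisors is $\Sigma$. The rings $\Lambda$, $\Lambda/n$
and $\bar\Lambda$ carry the involution $g\mapsto g^{-1}$. For a
projective module $P$ over one of them, $P^*$ is the linear dual, made a
left module by this involution. A {\em form} on $P$ is a map
$b:P\ra P^*$. The groups of forms with $b^*=b$ and with $b^*=-b$ are
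$\Herm(P)$ and $\Skew(P)$. Over $\Lambda$ and $\Lambda/n$, taking the
coefficient of $1\in G$ identifies them with the groups of symmetric and
of alternating $G$-invariant bilinear forms $b(v,v')$. We write
$\Inj(N,N')$ for the set of injective homomorphisms. A simple
$\Lambda$-module is {\em orthogonal} or {\em symplectic} if its
absolutely simple constituents are, and {\em unitary} if it is self-dual
but they are not. The {\em type} of a semisimple module is the set of
orthogonal simple modules which occur in it with odd multiplicity, and
the type of a projective module $P$ is that of $\bar P$.

\bigskip

\section*{\S 1 Isometries of Hermitian Modules}

In this section we fix $m$ and put $R:=\Lambda/m^2$. This is a finite
self-injective ring in which $2$ is invertible. Let $W$ be a projective
$R$-module with a unimodular hermitian form, and let $O(W)$ be its group
of isometries. A map $x:P\ra W$ from a projective module has an adjoint
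$x^*:W\ra P^*$. We call $x$ {\em isotropic} if $x^*x=0$, and a
{\em frame} if it is injective. A frame is the same as a split injection,
or as a map for which $\bar x$ is injective.

A statement is said to hold for {\em large} $W$ if it holds whenever $W$
has an isotropic free submodule whose rank exceeds a certain bound. The
bound may depend on $R$ and on the numbers of generators of the other
modules in the statement.

{\bf (1.1) Lemma.} {\em Let $P$ be projective, let $b\in\Herm(P)$, let
$x_0:P\ra W$ be a map and let $Y$ be a submodule of $W$. If $W$ is large,
there is a frame $x:P\ra W$ such that $x^*x=b$, $x^*|_Y=x_0^*|_Y$, and
$\bar x(\bar P)$ meets the image of $Y$ in $\bar W$ trivially. In
particular, every frame $x:P\ra W$ has an {\em isotropic dual}, that is,
an isotropic map $y:P^*\ra W$ with $x^*y=1$.}

{\em Proof.} Let $u$ be an isotropic frame and choose $v_0$ with
$u^*v_0=1$. Then $v_0-\frac12uv_0^*v_0$ is an isotropic dual of $u$.
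Applying this to an isotropic frame on a high power of $P$, we obtain as
many maps $u_i:P\ra W$ and $v_i:P^*\ra W$ as we wish, with
$u_i^*u_j=0$, $v_i^*v_j=0$ and $v_i^*u_j=\delta_{ij}$. There are only
boundedly many maps from $Y_1:=Y+x_0(P)$ to $P^*\oplus P$. We may
therefore assume that $(u_i^*,v_i^*)|_{Y_1}$ is the same for $i=1,2,3$.
Then $u:=u_1-u_2$ and $v:=v_1-v_3$ are isotropic and orthogonal to $Y_1$,
and $v^*u=1$. The map $x:=x_0+u+\frac12v(b-x_0^*x_0)$ satisfies both
equations. The remaining properties follow from $v^*x=1$ and $v^*Y=0$.
For the last assertion, apply the first to $b=0$, to $Y=x(P)$ and to any
$y_0$ with $x^*y_0=1$. \hfill $\square$

For an isotropic free submodule $I$ of $W$, let $\cH(I)$ be the group of
isometries which act trivially on $I$ and on $I^\perp/I$. They also act
trivially on $W/I^\perp=I^*$, so $\cH(I)$ has odd order. Two such
submodules are {\em opposite} if the pairing between them is perfect.

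For a projective module $P$ and a semisimple module $N$, let
$\Omega(P,N)$ be the set of pairs of maps $x:P\ra W$, $z:N\ra\bar W$ for
which $(\bar x,z):\bar P\oplus N\ra\bar W$ is injective. We consider the
$O(W)$-invariant map
\begin{equation}\label{gram}
\begin{array}{rcl}
\Omega(P,N)&\ra&\Herm(P)\times\Hom(N,\bar P^*)\times\Herm(N),\\
(x,z)&\mapsto&(x^*x,\ \bar x^*z,\ z^*z).
\end{array}
\end{equation}

{\bf (1.2) Proposition.} {\em Let $\Gamma$ be a subgroup of $O(W)$ which
contains $\cH(I_0)$ and $\cH(I_1)$ for two opposite isotropic free
submodules of rank $t>0$. If $W$ is large, then the map~(\ref{gram}) is
surjective and its fibres are the orbits of $\Gamma$.}

{\em Proof.} Surjectivity follows from Lemma~(1.1), applied to the sum of
$P$ and a projective cover $P'$ of $N$.

We call an isotropic free submodule $I$ of rank $t$ {\em good} if
$\cH(I)\subseteq\Gamma$, and first show that every such $I$ is good. Each
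$I'$ opposite to $I$ gives an isometry
$W\cong(I\oplus I^*)\perp I^\perp/I$. Comparing two of these, we see that
$\cH(I)$ permutes the opposites of $I$ transitively. Hence, if $I$ and
one of its opposites are good, then all its opposites are good. Now let
$I$ be arbitrary. By Lemma~(1.1) there is an $I_2$ opposite to $I_1$ with
$\bar I_2\cap\bar I=0$. Then $I_2\oplus I$ is a direct summand of $W$, so
by the same lemma there is an $I_3$ opposite to both $I_2$ and $I$. The
chain $I_0,I_1,I_2,I_3,I$ shows that $I$ is good.

Next let $e:P_1\ra W$ be an isotropic frame, where $P_1$ has boundedly
many generators. The rule $\alpha\mapsto1+e\alpha e^*$ is a homomorphism
from $\Skew(P_1^*)$ to $O(W)$, and we claim that its image lies in
$\Gamma$. By Lemma~(1.1) we may enlarge $e$ so that its image is a direct
sum of free modules $I^{(j)}$ of rank $t$. Then $\alpha$ is a sum of
forms supported on the blocks $(j,j')$ and $(j',j)$ for one pair of
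indices, and such a form gives an element of $\cH(I^{(j)})$. This proves
the claim.

We now show that two frames $x,x':P\ra W$ with $x^*x=x'^*x'=b$ lie in one
orbit. Comparing both with a third frame supplied by Lemma~(1.1), we may
assume that $(x,x')$ is a frame on $P\oplus P$. There is then an $x''$
with $x^*x''=x'^*x''=x''^*x''=b$ such that $(x,x',x'')$ is a frame. The
map $u:=x''-x$ satisfies $u^*u=0$ and $u^*x=0$, and $(x,u)$ is a frame.
Choose an isotropic $v:P^*\ra W$ with $x^*v=1$ and $u^*v=0$ such that
$(u,v)$ is a frame. By the claim, $1+uv^*-vu^*$ belongs to $\Gamma$, and
it sends $x$ to $x''$. In the same way $x'$ can be sent to $x''$.

Finally let $(x,z)$ and $(x',z')$ have the same image under~(\ref{gram}).
Lifting $z$ and $z'$, we obtain frames $x_1,x_1':P\oplus P'\ra W$ which
extend $x$ and $x'$. We can write
$x_1'^*x_1'-x_1^*x_1=\Delta+\Delta^*$, where $\Delta$ is radical and
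vanishes on $P$. Let $y$ be an isotropic dual of $x_1$. Then
$x_1+y\Delta$ is another lift of $(x,z)$, and it induces the same form as
$x_1'$. The previous paragraph completes the proof. \hfill $\square$

Let $b$ be either a skew-hermitian form on a projective module, or the
form $1-F$ on $W\cong W^*$ for some $F\in O(W)$. We put
\[\Sel_m(b):=\ker(b\bmod m),\qquad
\langle v,v'\rangle:=b(\tilde v,\tilde v')/m^2\in\QQ/\ZZ,\]
where $\tilde v$ and $\tilde v'$ are lifts modulo $m^2$. In both cases
$b$ and $b^*$ have the same kernel modulo $m$, so the pairing is well
defined. We also put $N(F):=\ker(1-\bar F)$. This semisimple module is
self-dual, since $\coker(1-\bar F)$ is both isomorphic and dual to it.

{\bf (1.3) Lemma.} {\em Let $F\in O(W)$, let $P$ be projective, let
$\iota:\bar P\ra\bar W$ be an isomorphism onto $N(F)$, and let
$y:P^*\ra W$ be isotropic with $\iota^*\bar y=1$. There are unique maps
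$x:P\ra W$ and $a:P\ra P^*$ with
\[y^*x=1\quad\textrm{and}\quad Fx=x-ya.\]
Moreover $\bar x=\iota$, the form $a$ is radical and skew-hermitian, and
$x$ induces an isomorphism $\Sel_m(a)\cong\Sel_m(1-F)$ which respects the
pairings.}

{\em Proof.} Consider the map
\[\Theta:W\oplus P^*\ra W\oplus P,\qquad
(v,v')\mapsto((1-F)v-yv',\ y^*v).\]
Suppose that $\bar\Theta(v,v')=0$. Since $\iota^*(1-\bar F)=0$, we get
$v'=0$. So $v\in N(F)$, and then $v=0$. As $P\cong P^*$, it follows that
$\bar\Theta$, and hence $\Theta$, is bijective. The two conditions say
that $\Theta\circ(x,a)=(0,1)$, so they have a unique solution, and modulo
$J$ this solution is $(\iota,0)$. Expanding $(Fx)^*(Fx)=x^*x$ gives
$a+a^*=0$. The map $x$ sends $\Sel_m(a)$ injectively into $\Sel_m(1-F)$.
If $v\in\Sel_m(1-F)$, then $\Theta(v,0)=(0,y^*v)$ modulo $m$, so that
$v=xy^*v$ and $ay^*v=0$; this proves surjectivity. The pairings agree
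because $x^*(1-F)x=a$. \hfill $\square$

\bigskip

\section*{\S 2 The Mass of a Symplectic Module}

In this section we study random skew-hermitian forms over $\Lambda$. We
begin with a fact which relates parities in characteristics $0$ and $l$.

{\bf (2.1) Lemma.} {\em Let $l$ be odd, and let $\delta$ be a
homomorphism from $G_0(\bar\FF_l[G])$ to an abelian group which kills
$[V]+[V^*]$ for all $V$. Then $\delta$ kills all orthogonal simple
modules if and only if it kills the reductions of all irreducible $\chi$
with $\nu(\chi)=1$.}

{\em Proof.} In each of the two characteristics, consider the subgroup of
the representation ring generated by the orthogonal representations. It
is generated by the irreducible orthogonal ones and the classes
$[V]+[V^*]$. By the appendix of \cite{Qu}, the decomposition map sends
the first of these subgroups onto the second. \hfill $\square$

From now on $\eps$ denotes a set of orthogonal simple $\Lambda$-modules.

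{\bf (2.2) Lemma.} {\em There are numbers $c(N')$, indexed by the
self-dual semisimple modules $N'$, such that $c(0)=c$ and the following
holds. Let $\mu_i$ be finite measures on the set of isomorphism classes
of self-dual semisimple modules of type $\eps$, and let $\kappa\ge0$.
Suppose that
\[\int|\Inj(N,N')|\,d\mu_i(N')\longrightarrow\kappa\,|\Herm(N)|\]
for every semisimple $N$. Then $\mu_i(N')\ra\kappa\,c(N')$ for every $N'$
of type $\eps$, and these limits add up to $\kappa$.}

{\em Proof.} Let $V$ run through the simple modules up to duality, and
put $Q=Q_V=|\End_G(V)|$. The module $N'$ is determined by its
multiplicities $d_V$. For $N=\bigoplus V^{h_V}$ we have
$|\Inj(N,N')|=\prod_V\iota_{h_V}(d_V)$, where
$\iota_h(d):=\prod_{0\le i<h}(Q^d-Q^i)$. Moreover $|\Herm(N)|$ is the
product of the numbers
\[|\Herm(V^h)|=Q^{h(h+1)/2},\quad Q^{h(h-1)/2},\quad Q^{h^2/2},\quad1\]
for $V$ orthogonal, symplectic, unitary and not self-dual respectively.
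By hypothesis every polynomial in the $Q_V^{d_V}$ has bounded integrals.
So every subsequence of $(\mu_i)$ has a further subsequence converging to
a measure $\mu$ whose moments are exactly $\kappa|\Herm(N)|$. It suffices
to compute $\mu$ from these moments.

By $Q$-binomial inversion, the indicator function of $d=j$ is
$\sum_h\lambda_{j,h}\iota_h(d)$, where
\[\lambda_{j,h}:=(-1)^{h-j}Q^{\binom{h-j}{2}}\binom{h}{j}_{\!Q}
\Big/|GL_h(\FF_Q)|=O_j(Q^{-h(h+1)/2}).\]
Thus $\sum_h|\lambda_{j,h}|\,|\Herm(V^h)|$ converges unless $V$ is
orthogonal. In that case we may assume that $d\equiv j\bmod2$ on the
support of $\mu$, so the indicator function of $d=j+1$ vanishes there. We
may therefore replace $\lambda_{j,h}$ by
\[\lambda_{j,h}+\frac{Q^{j+1}-1}{Q}\lambda_{j+1,h}=Q^{j-h}\lambda_{j,h},\]
after which the sum converges in this case too. Multiplying over all $V$
and integrating term by term, we find that $\mu(N')=\kappa\,c(N')$ with
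$c(N'):=\prod_V\sum_h\lambda_{d_V,h}|\Herm(V^h)|$.

For $N'=0$ put $t=1/Q$ and $(t)_h=\prod_{i=1}^h(1-t^i)$. The factor at
$V$ is $\sum_h(-t)^h/(t)_h$ in the first two cases,
$\sum_h(-t^{1/2})^h/(t)_h$ in the third, and
$\sum_h(-1)^ht^{h(h+1)/2}/(t)_h$ in the fourth. By Euler's identities it
equals $c_V$. \hfill $\square$

We define a random skew-hermitian form $a_\eps$ over $\Lambda$ as
follows. Choose a self-dual semisimple module $N$ of type $\eps$ with
probability $c(N)$, and then choose a radical skew-hermitian form on its
projective cover according to Haar measure. The next proof shows that
these probabilities do add up to $1$.

{\bf (2.3) Proposition.} {\em Let $P$ run through self-dual projective
$\Lambda$-modules of type $\eps$ in such a way that the multiplicity of
every simple module in $\bar P$ tends to infinity. Let $a\in\Skew(P)$ be
Haar distributed.\\
(a) For $N$ self-dual of type $\eps$, the probability that
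$\ker\bar a\cong N$ tends to $c(N)$.\\
(b) The law of $\Sel_m(a)$, with its pairing, tends to that of
$\Sel_m(a_\eps)$.\\
(c) For every finite $\Lambda$-module $B$, the expected number of
surjections from $\coker(a_\eps)$ to $B$ is $|(\Sym^2B)_G|$.}

{\em Proof.} (a) The module $\ker\bar a$ is self-dual. It has type
$\eps$, because $\bar a$ is an alternating matrix on the multiplicity
space of each orthogonal simple module. Let $z:N\ra\bar P$ be injective,
with $N$ any semisimple module. The image of the homomorphism
$\bar a\mapsto\bar az$ consists of those $\lambda:N\ra\bar P^*$ for which
$z^*\lambda$ is skew-hermitian, and so has index $|\Herm(N)|$. Hence the
expected value of $|\Inj(N,\ker\bar a)|$ is
$|\Herm(N)|\,|\Inj(N,\bar P)|/|\Hom(N,\bar P^*)|$. This tends to
$|\Herm(N)|$, and Lemma~(2.2) applies.\\
(b) Fix $\bar a$, and write $P=P_0\oplus P_1$ with $\bar P_0=\ker\bar a$.
The block $a_{11}$ is invertible, and $a$ is equivalent to the orthogonal
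sum of $a_{11}$ and $a_{00}-a_{01}a_{11}^{-1}a_{10}$. The block $a_{00}$
is Haar distributed among radical skew-hermitian forms, independently of
the other blocks. So the second summand is Haar distributed too.\\
(c) For a surjection $\phi:P^*\ra B$ we have an exact sequence
\[\textstyle\bigwedge^2P^*\ra P^*\otimes B\ra\Sym^2B\ra0.\]
The first two terms are cohomologically trivial, so their coinvariants
are $\Skew(P)$ and $\Hom_G(P,B)$. Hence $\phi a=0$ with probability
$|(\Sym^2B)_G|/|\Hom_G(P,B)|$, and the expected number of surjections
from $\coker(a)$ to $B$ tends to $|(\Sym^2B)_G|$. This number of
surjections is at most $\prod|\Hom(\coker\,\bar a,V)|$, the product being
over the composition factors $V$ of $B$. By the proof of (a) it has
bounded second moment, so we may pass to the limit using (b).
\hfill $\square$

If a skew-hermitian form $a$ on $P$ is injective, then
$a^{-1}(P^*)/P\cong\coker(a)$ is a cohomologically trivial symplectic
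module, which we call $M(a)$. Its pairing on $\coker(a)$ is induced by
the form $-a^{-1}$ on $P^*\otimes\QQ$, and its $m$-torsion is
$\Sel_m(a)$.

{\bf (2.4) Theorem.} {\em The form $a_\emptyset$ is almost surely
injective. For every cohomologically trivial symplectic module $M$, the
probability that $M(a_\emptyset)\cong M$ is $c\,w(M)/|\Aut(M)|$.}

{\em Proof.} A self-dual projective module of empty type carries a
unimodular skew-hermitian form. So, at each $l$, the non-injective forms
lie on a hypersurface. This proves the first assertion.

By Proposition~(2.3)(b), it remains to find the limit as $r\ra\infty$ of
the corresponding probability for a Haar distributed form $a$ on
$P=\Lambda^{2r}$. Put $E:=P^*$, fix a surjection $\phi:E\ra M$, and let
$E'$ be its kernel. It is projective because $M$ is cohomologically
trivial. Let $D_\phi$ be the set of those $a$ for which $a(P)=E'$ and
$\phi$ induces an isomorphism of symplectic modules $M(a)\cong M$. Each
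$a$ with $M(a)\cong M$ lies in $D_\phi$ for exactly $|\Aut(M)|$
surjections $\phi$, and there are $(1+o(1))|M|^{2r}$ surjections in all.
It therefore suffices to show that $D_\phi$ has measure
$(c+o(1))\,w(M)\,|M|^{-2r}$.

Consider the skew-hermitian forms $\beta$ on $E\otimes\QQ$ which induce,
modulo integers, the pull-back to $E$ of the pairing on $M$. Such forms
exist, since $E$ is projective and $2$ is invertible. They make up a
coset of $\Skew(E)$ and satisfy $\beta(E')\subseteq E^*$. The map
$a\mapsto-a^{-1}$ is a bijection from $D_\phi$ to the set of those
$\beta$ in this coset for which $\beta(E')=E^*$.

Write $E=E_0\oplus E_1$, where $E_0\ra M$ is a projective cover and
$E_1\subseteq E'$. Then $E'=E_0'\oplus E_1$ with $E_0'\subseteq JE_0$,
and dually $E_0^*\subseteq JE_0'^*$. As the pairing on $M$ is perfect,
$\beta_{00}:E_0\ra E_0'^*$ is surjective modulo $E_0^*$. By Nakayama's
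lemma and a comparison of ranks, it is bijective. So is its adjoint
$E_0'\ra E_0^*$. The block $E_0'\ra E_1^*$ extends to $E_0$ and is
therefore radical. It follows that $\beta(E')=E^*$ if and only if
$\beta_{11}\in\Skew(E_1)$ is unimodular.

Projective $\Lambda$-modules are determined by their characters
(\cite{Se2}, \S16.1). Hence $E_0'\cong E_0$, and $E_0$ is self-dual.
Since $\beta_{00}$ is a non-degenerate alternating form on
$E_0\otimes\QQ$, every $\chi$ with $\nu(\chi)=1$ occurs in $E_0$ with
even multiplicity. Lemma~(2.1), applied to
$\delta(V)=\dim\Hom_G(E_0,V)\bmod2$, shows that $E_0$ has empty type.
Thus $E_1$ is self-dual of empty type. By Proposition~(2.3)(a), the
proportion of $\beta$ in our coset with $\beta(E')=E^*$ tends to $c$.

At such a $\beta$, the derivative of $\beta\mapsto a=-\beta^{-1}$ is
$\dot\beta\mapsto a\dot\beta a$. It maps the lattice $\Skew(E')$ onto
$\Skew(P)$. So $D_\phi$ has measure $(c+o(1))/[\Skew(E'):\Skew(E)]$.

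Finally write $E'=\xi(E)$ with $\xi\in\End_\Lambda(E)$. At each $l$, the
index is the inverse absolute value of the determinant of
$\beta\mapsto\xi^*\beta\xi$. Let $E_\chi$ be the multiplicity space of
$\chi$, of dimension $2r\chi(1)$. Over $\bar\QQ_l$, the space of
skew-hermitian forms is dual to the sum of the spaces
$\bigwedge^2E_\chi$ for $\nu(\chi)=1$, $\Sym^2E_\chi$ for $\nu(\chi)=-1$,
and $E_\chi\otimes E_{\chi^*}$ for each remaining pair
$\{\chi,\chi^*\}$. Hence
\[[\Skew(E'):\Skew(E)]=\prod_l\prod_\chi
|\det\chi(\xi)|_l^{-(2r\chi(1)-\nu(\chi))}=\frac{|M|^{2r}}{w(M)},\]
as required. \hfill $\square$

{\em (2.5) Example.} Let $G$ be an $l$-group and $\Sigma=\{l\}$. Only the
trivial character has non-zero indicator, so $w(M)=|M_G|$ and
$c=\prod_{i\ge1}(1-l^{1-2i})$. For instance, let $G$ have order $l$ and
let a generator act on the hyperbolic plane $M=(\ZZ/l^2)^2$ with
eigenvalues $1+l$ and $1-l$. Then $w(M)=l^2$ and $|\Aut(M)|=l^3(l-1)$, so
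$M$ has mass $c/(l(l-1))$.

\bigskip

\section*{\S 3 The Family of Quadratic Twists}

We now return to the situation of the introduction, and take $d\ge3$ to
be at least the genus $g$ of $C$. For $f\in\cQ_d(k)$, let $\cA_f$ be the
N\'eron model of $A_f$ over $\tilde C_k$, and put
\[\hat W_f:=\varprojlim_nH^1(\tilde C_{\bar k},\cA_f[n]).\]
Let $F_f$ be the geometric Frobenius on this module. We define the
{\em type} of $f$ to be the type of the socle of $\Sel_m(A_f/L)$, and
write $\cQ_d^\eps(k)$ for the set of twists of type $\eps$.

{\bf (3.1) Lemma.} {\em\\
(a) The $\Lambda$-module $\hat W_f$ is projective, and
$\hat W_f/n=H^1(\tilde C_{\bar k},\cA_f[n])$. The cup product is a
unimodular hermitian form on $\hat W_f$, and $F_f$ is an isometry.\\
(b) The group $\Sel_m(A_f/L)$ is isomorphic to $\Sel_m(1-F_f)$, with the
Cassels--Tate pairing corresponding to $\pm\langle\ ,\ \rangle$. Its
socle is isomorphic to $N(F_f)$.\\
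(c) For each orthogonal simple module $V$ there is a character $\det_V$
of the isometry group, with values in $\{\pm1\}$, such that $V$ belongs
to the type of $f$ if and only if $\det_V(-F_f)=-1$.\\
(d) The type of $f$ is empty if and only if $L(A_f,\chi,s)$ has root
number $+1$ for all $\chi$ with $\nu(\chi)=1$.}

{\em Proof.} (a) At the branch points of $f$, inertia acts on $A_f[n]$
through $-1$ and the component group is a $2$-group. By (iii),
multiplication by $n$ is therefore an \'etale surjection on $\cA_f$. So
the sequences $0\ra\cA_f[n]\ra\cA_f[nn']\ra\cA_f[n']\ra0$ are exact. The
sheaf $\cA_f[n]$ is the direct image of its restriction to a dense open
set. Its $H^0$ and $H^2$ over $\bar k$ vanish, because $-1$ occurs in its
geometric monodromy. It follows that $\hat W_f$ is torsion-free and has
the stated reductions. Poincar\'e duality for such direct images
(\cite{De1}, Dualit\'e, 1.3) shows that the cup product defined by the
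Weil pairing is perfect. It is symmetric and invariant under $G$ and
$F_f$.

Let $G_l$ be a Sylow $l$-subgroup of $G$. By (iv), $\cA_f[l]$ is extended
by zero from the open set on which $G_l$ acts freely. Its cohomology is
therefore a perfect complex of $\FF_l[G_l]$-modules (\cite{De1}, Rapport,
4.9). This complex is concentrated in degree $1$, so $\hat W_f/l$ is free
over $\FF_l[G_l]$. Hence $\hat W_f$ is projective.\\
(b) The component groups have order prime to $m$, so every local Kummer
condition is the unramified condition. Thus
$\Sel_m(A_f/L)=H^1(\tilde C_k,\cA_f[m])$, and by the Hochschild--Serre
sequence this is the kernel of $1-F_f$ on $\hat W_f/m$. In its cup
product form (cf.\ \cite{Mi}, II.5), the Cassels--Tate pairing of $v$ and
$v'$ is $\partial v\cup v'\in H^3(\tilde C_k,\mu_m)$, where $\partial$ is
the Bockstein map for $\cA_f[m^2]$. Up to sign, $\partial v$ is the class
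of $(1-F_f)\tilde v/m$ in the coinvariants of $F_f$, which gives the
asserted formula. The socle of the Selmer group is dual to
$\coker(1-\bar F_f)$.\\
(c) The multiplicity space of $V$ in $\hat W_f/J\hat W_f$ is a
non-degenerate quadratic space over $\End_G(V)$. Let $\det_V$ be the
determinant on it. Every isometry $F$ of such a space satisfies
$\det(-F)=(-1)^{\dim\ker(1-F)}$.\\
(d) For self-dual $\chi$ we have
$L(A_f,\chi,s)=\det(1-q^{1-s}F_f\mid\Hom_G(\hat W_f,\chi))$, so the root
number is the determinant of $-F_f$ on this space. Now apply Lemma~(2.1)
to $\delta(V):=\det(-F_f\mid\Hom_G(\hat W_f,V))$. By (a), this function
is multiplicative, is compatible with reduction and satisfies
$\delta(V)\delta(V^*)=1$. \hfill $\square$

The sign in (b) is immaterial, since $a_\eps$ and $-a_\eps$ have the same
law.

For the rest of the section we fix $m$, and put $n:=m^2$, $R:=\Lambda/n$
and $U:=C\setminus Z$. Let $\cT$ be the local system on $U$ obtained by
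pushing $A[n]$ forward from $\tilde C$. Its fibre $T=A[n]\otimes R$ is a
free $R$-module. We note that
\begin{equation}\label{span}
\textrm{the geometric monodromy of $\cT$ additively generates
$\End_R(T)$.}
\end{equation}
Indeed, by (ii), Burnside's theorem and Nakayama's lemma, the elements
with trivial image in $G$ generate $\End(A[n])\otimes1$. The other
elements then supply right multiplication by $G$.

Let $\Conf_{2d}(U)$ be the scheme of reduced effective divisors $D$ of
degree $2d$ on $U$. Let $S$ be the scheme of pairs consisting of such a
$D$ and a square root of $\cO(D)$ in $\Pic^d(C)$. It is finite \'etale of
degree $2^{2g}$ over $\Conf_{2d}(U)$. It is also open in a projective
bundle over $\Pic^d(C)$, and so is geometrically connected. The
Poincar\'e bundle normalized at $z_0$ defines a double cover of
$C\times S$ which is branched along $D$ and split along $z_0\times S$.
This identifies $S(k)$ with the set of those $f\in\cQ_d(k)$ in which
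$z_0$ splits. The remaining $f$ arise from these by a constant quadratic
twist, which replaces $F_f$ by $-F_f$.

All ramification being tame, the modules $\hat W_f/n$ are the stalks of a
local system $\cW$ on $S$. Let $W$ be one geometric stalk and let
$\Gamma\subseteq O(W)$ be the geometric monodromy group.

We lift $(C,Z)$ to the ring $\cO$ of Witt vectors of $\bar k$. The tame
local system $\cT$ lifts to $U_\cO$, together with its $G$-action and
pairing and with the same geometric monodromy (\cite{SGA1}, XIII). Hence
$S$ and $\cW$ lift as well. We embed $\cO$ into $\CC$ and identify
$\bar\QQ_l$ with $\CC$.

{\bf (3.2) Lemma.} {\em For every $\bar\QQ_l$-local system $\cV$ on
$S_\cO$ with finite monodromy, $H_c^i(S_{\bar k},\cV)$ and
$H^i_c(S(\CC),\cV)$ have the same dimension. The monodromy group of $\cW$
on $S(\CC)$ is $\Gamma$.}

{\em Proof.} We use the following result (\cite{Ka1}, 4.7.1). Let $h$ be
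the complement of a relative normal crossings divisor in a smooth proper
morphism, over a normal base with generic point of characteristic $0$.
Then the functors $R^ih_!$ preserve lisse sheaves. The ordered
configuration space of $U_\cO$ is a tower of such morphisms. The direct
image of $\cV$ on $\Conf_{2d}(U_\cO)$ is a summand of the direct image of
a lisse sheaf on the ordered space. So the compactly supported cohomology
of $\cV$ is lisse, hence constant, on ${\rm Spec}\,\cO$. In the top
degree this shows that a connected finite \'etale cover of $S_\cO$ has
connected geometric fibres, which gives the second assertion.
\hfill $\square$

{\bf (3.3) Proposition.} {\em The module $W$ has an isotropic submodule
isomorphic to $T^{d-1}$. The group $\Gamma$ contains $\cH(I)$ and
$\cH(I')$ for two opposite isotropic submodules isomorphic to $T$.}

{\em Proof.} By Lemma~(3.2) we may work over $\CC$. A point of $S$ is
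then a set $D\subset U$ of $2d$ points, together with a quadratic
character of $\pi_1(C\setminus D)$ which is non-trivial around each of
them. We let $\pi:=\pi_1(U\setminus D)$ act on $T$ through the twisted
representation $\rho$. Then $W$ is the group of parabolic classes in
$H^1(\pi,T)$, that is, of classes which vanish on the loop around each
puncture.

Choose a small closed disc $\Delta\subset U$ containing exactly two
points of $D$, and place the base point on its boundary. Let
$\gamma_1,\gamma_2$ be loops around these points with
$\gamma_1\gamma_2=\partial\Delta$. Let $\gamma_3$ be a loop, outside
$\Delta$, around a third point. Each $\gamma_i$ acts on $T$ as $-1$. We
have $\pi=\pi^0*\langle\gamma_1\rangle$, where $\pi^0$ is the fundamental
group of the part of $U\setminus D$ outside $\Delta$. Every class
contains exactly one cocycle $\varphi$ with $\varphi(\gamma_1)=0$. So $W$
is the group of parabolic {\em cocycles} on $\pi^0$.

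Let $I\subset W$ be the group of coboundaries on $\pi^0$. It is
isomorphic to $T$, since $\rho(\gamma_3)=-1$. The element of $I$ attached
to $v\in T$ is the Mayer--Vietoris boundary of
$v\in H^0(\partial\Delta,T)$, so its cup product with $\varphi$ is, up to
sign, the pairing of $v$ with $\varphi(\gamma_1\gamma_2)$. Hence
$I^\perp$ consists of the cocycles which vanish on $\partial\Delta$.
These are the parabolic cocycles on $\pi':=\pi_1(U\setminus D')$, where
$D':=D\setminus\Delta$. In particular $I$ is isotropic, and
$W':=I^\perp/I$ is the analogue of $W$ for $D'$. The first assertion
follows by induction on $d$.

Let $I'$ be defined in the same way by a disc with boundary
$\gamma_2\gamma_3$. Its element attached to $v$ is represented by a
cocycle with $\varphi(\gamma_2)=0$ and $\varphi(\gamma_1)=-2v$. So
$\varphi(\gamma_1\gamma_2)=-2v$, and $I'$ is opposite to $I$. By symmetry
it remains to prove that $\cH(I)\subseteq\Gamma$.

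Let $\gamma\in\pi'$ satisfy $\rho(\gamma)=1$. Carry $\Delta$ along
$\gamma$ by a compactly supported isotopy of $U$ which fixes $D'$. We
obtain a homeomorphism which is the identity on $\Delta$ and acts on
$\pi'$ as conjugation by $\gamma^{\pm1}$. It preserves the quadratic
character, so it defines a loop in $S$. The monodromy of $\cT$ along the
path of the base point is $\pm1$. Hence, up to sign, the loop acts on $W$
by composing cocycles with this homeomorphism. For $\varphi\in I^\perp$
and $\sigma\in\pi'$ we have
\[\varphi(\gamma\sigma\gamma^{-1})=\varphi(\sigma)+
(1-\rho(\sigma))\varphi(\gamma).\]
The square of the loop thus gives an element of $\Gamma\cap\cH(I)$. Under
the homomorphism
\begin{equation}\label{heis}
\cH(I)\ra\Hom_R(W',T),\qquad u\mapsto(u-1)|_{I^\perp},
\end{equation}
it maps to $\pm2\theta_\gamma$, where
$\theta_\gamma(\varphi):=\varphi(\gamma)$.

The maps $\theta_\gamma$ form an additive group, and
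$\theta_{\sigma\gamma\sigma^{-1}}=\rho(\sigma)\theta_\gamma$. By
(\ref{span}) this group is an $\End_R(T)$-module. A class killed by all
$\theta_\gamma$ is inflated from $H^1(\rho(\pi'),T)$, which vanishes
because $\rho(\pi')$ contains the central element $-1$. So finitely many
$\theta_\gamma$ embed $W'$ into a power of $T$. As $T$ is an injective
$R$-module, every map $W'\ra T$ extends to this power, and is therefore
itself of the form $\theta_\gamma$. Thus (\ref{heis}) is surjective on
$\Gamma\cap\cH(I)$.

Let $e:T\ra W$ be the inclusion of $I$. The kernel of (\ref{heis}) is
central in $\cH(I)$, and consists of the maps $1+e\alpha e^*$ with
$\alpha\in\Skew(T^*)$. The commutator of two elements with images
$\theta$ and $\theta'$ has
$\alpha=\pm(\theta\theta'^*-\theta'\theta^*)$. Since $d\ge3$, the module
$W'$ has $T$ as a direct summand, and we may take $\theta$ surjective.
Then $\theta\theta'^*$ is an arbitrary map $T^*\ra T$. So $\Gamma$
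contains the kernel as well. \hfill $\square$

{\bf (3.4) Proposition.} {\em Let $P$ be a projective and $N$ a
semisimple $R$-module. There is a constant $B_1$, independent of $d$,
such that for all $i\ge0$ and all characters $\psi:O(W)\ra\{\pm1\}$,
\[\dim H_c^{4d-i}(S_{\bar k},\CC[\Omega(P,N)]\otimes\psi)\le B_1^{i+1}.\]}

{\em Proof.} We first recall a result of \cite{EVW}. Let $H$ be an
abelian group of odd order. Identify $H$ with the class of involutions in
$H\rtimes\{\pm1\}$, so that the braid group ${\cal B}_h$ acts on $H^h$ by
the Hurwitz moves $(v,v')\mapsto(2v-v',v)$. By Lemma~3.2 and Theorem~6.1
of \cite{EVW}, the dimension of $H_i({\cal B}_h,\CC[H^h])$ is periodic in
$h$, with period independent of $i$, once $h$ exceeds a linear function
of $i$. By Proposition~2.5 there, it is at most exponential in $h$. Hence
there is a constant $B_0=B_0(H)$ with
\begin{equation}\label{evw}
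\dim H_i({\cal B}_h,\CC[H^h])\le B_0^{i+1}\quad\textrm{for all $i$ and
$h$.}
\end{equation}

We again work over $\CC$, now with a tangential base point at $z_0$. The
groups of all cocycles $Z^1(\pi,T)$ form a local system on $S$, of which
$\cW$ is a subquotient. If $P\oplus N$ has $s$ generators, then
$\Omega(P,N)$ is an equivariant quotient of a subset of $W^s$. As all
monodromy groups are finite, $\CC[\Omega(P,N)]$ is a direct summand of
$\cV:=\CC[Z^1(\pi,H)]$, where $H:=T^s$.

Choose disjoint properly embedded arcs in $U$, say $r$ of them, whose
complement is an open disc. We stratify $S$ by the number $j$ of points
of $D$ which lie on the arcs. The $j$-th stratum is a disjoint union of
at most $2^{2g+j+r}$ copies of the oriented manifold
$\RR^j\times\Conf_{2d-j}(\RR^2)$, of dimension $4d-j$. The fundamental
group ${\cal B}_{2d-j}$ of one copy acts in the usual way on $2d-j$
members of a free basis of $\pi$, and fixes the other $j+r$ members. So
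$\cV$ restricts to a sum of $|H|^{j+r}$ copies of $\CC[H^{2d-j}]$. The
Hurwitz moves are unipotent, hence of odd order, so $\psi$ restricts to
the trivial character. By excision, Poincar\'e duality on the strata and
(\ref{evw}), the dimension in question is at most
\[\sum_{j=0}^i2^{2g+j+r}\,|H|^{j+r}B_0^{i-j+1}.\]
This proves the proposition. \hfill $\square$

{\bf (3.5) Corollary.} {\em Put $\Omega:=\Omega(P,N)$. Let
$\Psi:\Omega\times\Omega\ra\RR_{\ge0}$ be $O(W)$-invariant, with
$\sum_{\omega'}\Psi(\omega,\omega')\le1$ for all $\omega$, and put
$\Phi(F):=\sum_\omega\Psi(\omega,F\omega)$. Suppose that $d$ and $q$ are
large and that $\cQ_d^\eps(k)$ is not empty. Then the mean of $\Phi(F_f)$
over $\cQ^\eps_d(k)$ differs from the mean of $\Phi$ over $O(W)$ by
$O(q^{-1/2})$. The lower bounds for $d$ and $q$ and the implied constant
are independent of $d$, $q$ and $\Psi$.}

{\em Proof.} Let $\psi:O(W)\ra\{\pm1\}$ be a character, and decompose
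$\CC[\Omega]\otimes\psi$ into irreducible representations $\sigma$ of
$O(W)$, with multiplicities $m_\sigma$. The matrix $\Psi$ commutes with
$O(W)$, and its eigenvalues have absolute value at most $1$. So
$\psi\Phi=\sum t_\sigma\,{\rm tr}\,\sigma$ with $|t_\sigma|\le m_\sigma$.
The Frobenius elements of the points of $S(k)$ lie in one coset
$F_0\Gamma$. We apply the trace formula to each $\sigma$. The top degree
contributes $q^{2d}$ times the mean of ${\rm tr}\,\sigma$ over
$F_0\Gamma$. By \cite{De2}, the eigenvalues in degree $4d-i$ have
absolute value at most $q^{2d-i/2}$. For $q\ge4B_1^2$, Proposition~(3.4)
therefore gives
\[q^{-2d}\sum_{f\in S(k)}(\psi\Phi)(F_f)=
\frac1{|\Gamma|}\sum_{F\in F_0\Gamma}(\psi\Phi)(F)+O(q^{-1/2}).\]
The same holds for the functions $1$ and $F\mapsto\Phi(-F)$ in place of
$\Phi$, since they have the same shape.

Let $\Gamma^+\subseteq\Gamma$ be the common kernel of the characters
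$\det_V$; its index is bounded. By Lemma~(3.1)(c), the condition of
having type $\eps$ is detected by a bounded linear combination of
characters $\psi$. In each of $F_0\Gamma$ and $-F_0\Gamma$ it defines
either the empty set or a coset of $\Gamma^+$, and by hypothesis the two
sets are not both empty. So it suffices to show that the mean of $\Phi$
over any coset of $\Gamma^+$ is its mean over $O(W)$, and is bounded.

The groups $\cH(I)$ and $\cH(I')$ of Proposition~(3.3) have odd order and
so lie in $\Gamma^+$, and $W$ is large if $d$ is. By Proposition~(1.2),
$\Gamma^+$ and $O(W)$ have the same orbits on $\Omega$. Hence $F\omega$
is uniformly distributed on $O(W)\omega$ as $F$ runs through a coset of
$\Gamma^+$. The two means therefore agree, and they are at most the
number of orbits. \hfill $\square$

\bigskip

\section*{\S 4 The Distribution of Selmer and Brauer Groups}

The moments of a Selmer group grow too fast to determine its law
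directly. We shall instead apply Lemma~(2.2) to the socle, after
weighting each twist by the number of ways in which a given
skew-hermitian form arises from it.

We keep $m$, $R$ and $W$ as in \S3. Let $P$ be a self-dual projective
$R$-module and let $a\in\Skew(P)$ be radical. For an injection
$\iota:\bar P\ra\bar W$, let $\tau(\iota)$ be the number of isotropic
maps $y:P^*\ra W$ with $\iota^*\bar y=1$. For large $d$ it is positive,
by Lemma~(1.1). For $F\in O(W)$ we put
\[e_a(F):=\sum_{(x,y)}\tau(\bar x)^{-1},\]
where $x:P\ra W$ is a frame, $y$ is an isotropic dual of $x$, and
$Fx=x-ya$. If $e_a(F)\ne0$, then $N(F)\cong\bar P\oplus N_1(F)$ for a
self-dual module $N_1(F)$.

{\bf (4.1) Proposition.} {\em There are numbers $\kappa=\kappa(P,d)$,
independent of $a$, with $0\le\kappa\le|\Herm(P)|$ and $\kappa(0,d)=1$,
such that the following holds. For every semisimple $N$, and for $d$ and
$q$ as in Corollary~(3.5), the mean of $e_a(F_f)\,|\Inj(N,N_1(F_f))|$
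over $\cQ_d^\eps(k)$ is $\kappa\,|\Herm(N)|+O(q^{-1/2})$.}

{\em Proof.} For $\omega=(x,z)$ and $\omega'$ in $\Omega(P,N)$, let
$\tau(\bar x)\Psi(\omega,\omega')$ be the number of isotropic duals $y$
of $x$ with $\omega'=(x-ya,z)$. The sum
$\sum_{\omega'}\Psi(\omega,\omega')$ is at most $1$ and is independent of
$a$ and $z$. By Proposition~(1.2) it depends only on $b=x^*x$; we call it
$\kappa_b$ and put $\kappa:=\sum_{b\in\Herm(P)}\kappa_b$. Counting the
maps $z:N\ra N(F)$ for which $(\bar x,z)$ is injective, we find
\[\Phi(F)=|\Hom(N,\bar P)|\ e_a(F)\ |\Inj(N,N_1(F))|.\]
As $a$ is radical and skew-hermitian, $(x,z)$ and $(x-ya,z)$ have the
same image under~(\ref{gram}), and so lie in the same orbit. Each orbit
therefore contributes $\kappa_b$ to the mean of $\Phi$ over $O(W)$. By
Proposition~(1.2) this mean is
$\kappa\,|\Hom(N,\bar P^*)|\,|\Herm(N)|$. Since $\bar P\cong\bar P^*$,
Corollary~(3.5) gives the result. \hfill $\square$

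We can now prove the main result. We write $\Sel_\Sigma$ for the union of
the groups $\Sel_m$.

{\bf (4.2) Theorem.} {\em Assume conditions (i)--(iv) of the
introduction. Let $q$ and $d$ tend to infinity independently, through
values for which $\cQ^\eps_d(k)$ is not empty, and let $f$ be uniformly
distributed in $\cQ^\eps_d(k)$.\\
(a) For every $m$, the law of $\Sel_m(A_f/L)$, as a $G$-module with its
Cassels--Tate pairing, tends to the law of $\Sel_m(a_\eps)$.\\
(b) For every finite $\Lambda$-module $B$, the mean number of surjections
from the Pontryagin dual of $\Sel_\Sigma(A_f/L)$ to $B$ tends to
$|(\Sym^2B)_G|$.\\
(c) Let $\eps$ be empty; equivalently, let $L(A_f,\chi,s)$ have root
number $+1$ whenever $\nu(\chi)=1$. Then, with probability tending to
$1$, the groups $A_f(L)$ and $\Sha(A_f/L)$ are finite. When they are,
$\Sha(A_f/L)_\Sigma$ is cohomologically trivial. For every
cohomologically trivial symplectic module $M$, the probability that
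$\Sha(A_f/L)_\Sigma\cong M$ tends to $c\,w(M)/|\Aut(M)|$.}

{\em Proof.} (a) By Proposition~(4.1) for $P=0$ and Lemma~(2.2), the
probability that $N(F_f)\cong N'$ tends to $c(N')$ for every self-dual
$N'$ of type $\eps$. Fix such an $N'$, and let $P$ be its projective
cover over $R$. It suffices to argue along subsequences, so we may assume
that $\kappa(P,d)$ has a limit $\kappa$.

For a radical $a\in\Skew(P)$, let $\mu_a$ be the law of $N_1(F_f)$
weighted by $e_a(F_f)$. This is a finite measure on self-dual modules of
empty type. By Proposition~(4.1) and Lemma~(2.2), $\mu_a(0)$ tends to
$\kappa c$. The point is that this limit does not depend on $a$.

Suppose that $N(F)\cong N'$. By Lemma~(1.3), the triples $(x,y,a)$ which
occur in the sums $e_a(F)$ correspond bijectively to the pairs
$(\iota,y)$ of that lemma. Hence $\sum_ae_a(F)=|\Aut_G(N')|$. The same
lemma shows that $\Sel_m(1-F)\cong\Sel_m(a)$ whenever $e_a(F)\ne0$. So,
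for any module with pairing $M$, Lemma~(3.1)(b) gives
\[{\rm Prob}\big(N(F_f)\cong N',\ \Sel_m(A_f/L)\cong M\big)=
\frac1{|\Aut_G(N')|}\sum_{a:\ \Sel_m(a)\cong M}\mu_a(0).\]
All terms on the right have the same limit, and if the sum is extended
over all $a$ then the right side tends to $c(N')$. The displayed
probability therefore tends to $c(N')$ times the proportion of radical
forms $a$ with $\Sel_m(a)\cong M$. This is the corresponding probability
for $a_\eps$. Since $M$ determines $N'$ as its socle, (a) follows.\\
(b) The number of surjections is at most $\prod|\Hom(N(F_f),V)|$, the
product being over the composition factors $V$ of $B$. By
Proposition~(4.1) for $P=0$ it has bounded second moment. So (b) follows
from (a) and Proposition~(2.3)(c).\\
(c) The two descriptions of the family agree by Lemma~(3.1)(d). Choose
$m$ such that $m/\prod_{l\in\Sigma}l$ kills $M$. Then
$\Sel_\Sigma\cong M$ if and only if $\Sel_m\cong M$. By (a) and
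Theorem~(2.4), the probability of this event tends to
$c\,w(M)/|\Aut(M)|$, and these limits add up to $1$. So $\Sel_\Sigma$ is
finite with probability tending to $1$. In that case $A_f(L)$ is finite
and $\Sha(A_f/L)_\Sigma=\Sel_\Sigma$. This module is isomorphic to the
cokernel of the injective endomorphism $1-F_f$ of the projective module
$\hat W_f$, and so is cohomologically trivial. Finally, by \cite{KT}, the
Tate--Shafarevich group of an abelian variety over a global function
field is finite as soon as one of its primary parts is. \hfill $\square$

In the situation of (c), the class of $M=\Sha(A_f/L)_\Sigma$ in
$K_0T(\Lambda)$ is, up to sign, the refined Euler characteristic of the
complex $1-F_f:\hat W_f\ra\hat W_f$ in the sense of \cite{BKS}. So $w(M)$
is the $\Sigma$-part of $\prod_\chi L(A_f,\chi,1)^{\nu(\chi)}$. Among the
symplectic modules with a given refined Euler characteristic, each thus
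occurs with frequency inversely proportional to its number of
automorphisms.

{\bf (4.3) Corollary.} {\em Let $G$ be any finite group, $p$ an odd
prime, $\Sigma$ a non-empty finite set of primes not dividing $2p$, and
$M$ a cohomologically trivial symplectic $\Lambda$-module. There is a
finite field $k$ of characteristic $p$ over which there are infinitely
many smooth projective geometrically connected elliptic surfaces $X$ with
a free action of $G$, such that $\Br(X)$ is finite and
$\Br(X)_\Sigma\cong M$.}

{\em Proof.} By \cite{Se1}, Proposition~15, $G$ acts freely on a smooth
projective connected curve $\tilde C$ over $\bar\FF_p$. Put
$C:=\tilde C/G$, and choose a map $t:C\ra\PP^1$ which is \'etale above
$0$, $1$ and $\infty$. Let $A$ be the curve $y^2=x(x-1)(x-t)$, and define
everything over a large finite field $k_0$.

The curve $A$ is tamely ramified and its component groups have order $2$
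or $4$. For odd $l\ne p$, the $l$-division field of the Legendre curve
has geometric Galois group $SL_2(\FF_l)$ (see \cite{Ig}). It is
unramified outside $0$, $1$ and $\infty$, and is therefore linearly
disjoint from $\bar\FF_p(\tilde C)$. So conditions (i)--(iv) hold.

If $k_0$ is large, the proof of Corollary~(3.5) shows that $\cQ_d(k_0)$
is non-empty for all large $d$. Let $f$ belong to it and let
$\nu(\chi)=1$. By the Grothendieck--Ogg--Shafarevich formula,
$L(A_f,\chi,s)$ has degree $\chi(1)(4g-4+4\deg t+4d)$, which is even.
Also $F_f$ has determinant $\pm1$ on $\Hom_G(\hat W_f,\chi)$. So the root
number becomes $+1$ over every extension $k$ of $k_0$ of even degree.
Thus $\cQ_d^\emptyset(k)$ is not empty.

By Theorem~(4.2)(c) we can fix such a $k$ so that, for all large $d$, a
positive proportion of the $f\in\cQ_d^\emptyset(k)$ have finite
$\Sha(A_f/L)$ with $\Sigma$-part $M$. Let $X$ be the minimal regular
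model of $A_f$ over $\tilde C_k$. The group $G$ acts freely on $X$,
because it acts freely on $\tilde C$. By \cite{Gr}, \S4, there is a
canonical isomorphism $\Br(X)\cong\Sha(A_f/L)$. The second Betti number
of $X$ grows with $d$, so we obtain infinitely many surfaces.
\hfill $\square$

\bigskip

\end{document}
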